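\documentclass[a4paper,leqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,margin=90pt]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\def\FF{\mathbb F}\def\QQ{\mathbb Q}\def\ZZ{\mathbb Z}\def\XX{\mathbb X}
\def\Ascr{\mathscr A}\def\Bscr{\mathscr B}\def\Gscr{\mathscr G}
\def\Mscr{\mathscr M}\def\Oscr{\mathscr O}\def\Pscr{\mathscr P}
\def\Bsf{\mathsf B}\def\Esf{\mathsf E}\def\Fsf{\mathsf F}
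\def\Isf{\mathsf I}\def\Ksf{\mathsf K}

\title[Algebraicity of Barsotti-Tate groups]{The basic Newton stratum and the algebraicity of Barsotti-Tate groups in small codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a Barsotti-Tate group of dimension $r$ and height $r+s$ on a smooth projective variety in characteristic $p$. We assume that its Hodge line bundle is ample and that the variety is immersed with codimension $c$ in the deformation spaces of the fibres. If $\gcd(r,s)\geq 2c+3$, we show that the group comes from an abelian scheme. No polarisation, no lift to characteristic zero and no condition on Frobenius eigenvalues is assumed.

The abelian scheme is recovered from the basic Newton stratum. Using connectedness theorems for Grassmannians inside the Rapoport-Zink space, we prove that the monodromy along a part of this stratum is a cocompact lattice in a $p$-adic group of higher rank. Margulis' theorem then supplies the global data.
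\end{abstract}

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$ and let $X$ be a smooth connected projective variety over $k$. We fix a Barsotti-Tate group $\Gscr$ over $X$ of dimension $r\geq1$ and height $n=r+s$, where $s\geq 1$. We write $\omega$ for the determinant of its sheaf of invariant differentials. For $x\in X(k)$ the equal characteristic deformation space $\Def(\Gscr_x)$ is formally smooth of dimension $rs$, and $\Gscr$ defines a morphism
\[
 \widehat X_x\longrightarrow \Def(\Gscr_x).
\]
We call $\Gscr$ \emph{immersive} if all these morphisms are closed immersions, that is, if the Kodaira-Spencer map is injective at every point. We put
\[
 c:=rs-\dim X,\qquad e:=\gcd(r,s).
\]

Examples come from Shimura varieties. Take a compact unitary Shimura variety as in \cite{Ko92}, of signature $(r,s)$ at one real place and definite at the others, and reduce it at a totally split prime of good reduction. By the Serre-Tate theorem, a direct factor of the Barsotti-Tate group of the universal abelian scheme is immersive with $c=0$, and $\omega$ is ample. One gets examples with $c>0$ by restricting to smooth subvarieties.

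Hamacher \cite{Ha15} determined the dimensions and closures of the Newton strata of such Shimura varieties and used the Serre-Tate theorem to carry the result over to deformation spaces. We go in the opposite direction. We start from an abstract family and use its Newton stratification to find the abelian scheme.

\subsection{The main results}

\begin{theorem}\label{thm main}
Assume that $\Gscr$ is immersive, that $\omega$ is ample and that
\begin{equation}\label{eq range}
 e\geq 2c+3 .
\end{equation}
Then there exist a connected finite \'etale cover $X'\to X$, a CM field $\Esf$ with a place $u$ such that $\Esf_u=\QQ_p$, an integer $N\geq1$, and a polarised abelian scheme $A$ over $X'$ with an action of $O_\Esf$, such that
\[
 A[u^\infty]\cong \Gscr_{X'}^{N}.
\]
\end{theorem}

A bound on $c$ is necessary, and for $r=s$ the bound (\ref{eq range}) has the right order of magnitude. In section~\ref{sect example} we give a counterexample with $c=2e-2$.

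The hypotheses mention no number field. It is produced by our second theorem. Let $X^b\subset X$ be the basic Newton stratum, i.e.\ the reduced closed subscheme where $\Gscr$ is isoclinic. Let $\XX$ be the minimal isoclinic group of dimension $r$ and height $n$. Its group of self-quasi-isogenies is $J\cong\GL_e(D)$, for a central division algebra $D$ over $\QQ_p$. We denote by $J^0$ the subgroup of elements of height zero. In section~\ref{ss sheets} we define a closed subscheme $Z\subset X^b$ whose fibres are certain quotients of $\XX$ by subgroups of $\alpha_p^e$.

\begin{theorem}\label{thm lattice}
Assume that $\Gscr$ is immersive and that {\rm(\ref{eq range})} holds. For every connected component $Z_0$ of $Z$ there exist a discrete cocompact subgroup $\Gamma\subset J^0$, an \'etale $\Gamma$-torsor $\widetilde Z\to Z_0$ and a $\Gamma$-equivariant quasi-isogeny $\XX_{\widetilde Z}\to\Gscr_{\widetilde Z}$.
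\end{theorem}

\subsection{Application to $F$-isocrystals}

One expects irreducible local systems and overconvergent $F$-isocrystals over finite fields to be of geometric origin up to twist; see \cite[Question~1.4]{Dr12} and the introduction of \cite{KP21}. For the Dieudonn\'e crystals considered here we obtain geometric origin over $k$, in every rank.

\begin{corollary}
Under the hypotheses of Theorem~\ref{thm main}, the $F$-isocrystal of $\Gscr$ is a direct summand of the first crystalline cohomology of an abelian scheme over $X$.
\end{corollary}

\begin{proof}
The Weil restriction of $A$ along $X'\to X$ is an abelian scheme. Its Barsotti-Tate group has the Weil restriction of $\Gscr_{X'}$ as a direct factor. The trace map shows that $\Gscr$ is a direct factor of the latter up to isogeny.
\end{proof}

\subsection{Earlier work and limitations}

Results of this kind have mostly concerned rank two. Drinfeld's work on the Langlands correspondence attaches abelian schemes to certain rank two local systems on curves; see the introduction of \cite{KP21}. Xia \cite{Xi13} and Krishnamoorthy \cite{Kr22} study versal Barsotti-Tate groups of height two on curves by lifting them to characteristic zero. That lifting uses the bijectivity of the Kodaira-Spencer map, so it is not available when $c>0$. Krishnamoorthy and P\'al \cite{KP21} extend a \emph{given} abelian scheme from an ample curve by combining Serre-Tate theory with Lefschetz theorems for formal schemes. Section~\ref{ss algebraisation} follows their method. The new point here is the construction of an abelian scheme to start from.

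The general problem of deciding which Barsotti-Tate groups on projective varieties come from abelian schemes is not solved here. We use immersivity in an essential way to prove that $\Gamma$ is discrete. We also treat only groups without additional structure, so there is no statement for the symplectic group.

\subsection{Overview}

In section~\ref{sect RZ} we describe a family of Grassmannians in the Rapoport-Zink space of $\XX$. They are analogues of the Moret-Bailly lines and are indexed by the vertices of a simply connected complex. Section~\ref{sect grass} shows that unramified morphisms of small codimension to a Grassmannian are embeddings, by the argument of Fulton and Hansen \cite{FH79}. In section~\ref{sect monodromy} we apply this over each Grassmannian and glue along the complex, which proves Theorem~\ref{thm lattice}. In section~\ref{sect EO} we use the Hasse invariants of Goldring and Koskivirta \cite{GK19} (see also Boxer \cite{Bo15}) to find a subset of $Z$ to which Lefschetz theorems apply. In section~\ref{sect abelian} we apply Margulis' theorem, imitate the uniformisation morphism of \cite[ch.~6]{RZ96}, and algebraise.

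\begin{notation}
We write $r=er_0$, $s=es_0$, $h=r_0+s_0$ and $m=\lfloor e/2\rfloor$. In sections~\ref{sect RZ} and \ref{sect monodromy}--\ref{sect abelian} we assume that $\Gscr$ is immersive and that (\ref{eq range}) holds. In particular
\[
 e\geq3,\qquad c\leq m-1\leq e-m-1 .
\]
We use covariant Dieudonn\'e theory and write $\sigma$ for the Frobenius of $W(k)$.
\end{notation}

\section{Grassmannians in the Rapoport-Zink space}\label{sect RZ}

\subsection{Minimal lattices}

Let $(\mathbf N,F)$ be the isoclinic isocrystal over $k$ of height $n$ and slope $s_0/h$. We choose integers $\alpha,\beta$ with $\alpha s_0+\beta h=1$ and put
\[
 \Phi=p^{-s_0}F^h,\qquad \Pi=p^\beta F^\alpha .
\]
These operators commute, and $F=\Pi^{s_0}\Phi^\beta$, $p=\Pi^h\Phi^{-\alpha}$. We call a lattice $\Lambda\subset\mathbf N$ \emph{minimal} if $\Phi\Lambda=\Lambda$ and $\Pi\Lambda\subset\Lambda$. Then
\begin{equation}\label{eq FV}
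 F\Lambda=\Pi^{s_0}\Lambda,\qquad V\Lambda=\Pi^{r_0}\Lambda .
\end{equation}
The invariants $\mathbf N^\Phi$ form a vector space of dimension $e$ over the division algebra $\QQ_{p^h}[\Pi]$, and $J$ is its automorphism group. Via $\Lambda\mapsto\Lambda^\Phi$, minimal lattices correspond to lattices over the maximal order. Their classes modulo $\Pi^{\ZZ}$ are therefore the vertices of the Bruhat-Tits building of $\SL_e(D)$.

We fix a minimal lattice $\Lambda_0$ and let $\XX$ be the group with Dieudonn\'e module $\Lambda_0$. For any lattice $\Lambda$ we put
\[
 j(\Lambda)=\operatorname{length}\bigl(\Lambda/(\Lambda\cap\Lambda_0)\bigr)-\operatorname{length}\bigl(\Lambda_0/(\Lambda\cap\Lambda_0)\bigr).
\]
This function is $J^0$-invariant and satisfies $j(\Pi\Lambda)=j(\Lambda)-e$.

Let $\Mscr$ be the formal scheme over $k$ which classifies Barsotti-Tate groups with a quasi-isogeny of height zero from $\XX$ \cite[Thm.~2.16]{RZ96}. Its $k$-points are the Dieudonn\'e lattices $M\subset\mathbf N$ with $j(M)=0$. By rigidity of quasi-isogenies, its completion at a point is the deformation space of the corresponding group.

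Let $\Lambda$ be minimal with $0\leq j(\Lambda)\leq e$. By (\ref{eq FV}), the quotient $\Lambda/\Pi\Lambda$ is the Dieudonn\'e module of a subgroup $\alpha_p^e$ of the group attached to $\Pi\Lambda$. Subgroup schemes of $\alpha_p^e$ correspond to subbundles of its Lie algebra. Dividing by them gives a proper monomorphism, hence a closed immersion, from a Grassmannian to $\Mscr$. Its image $G_\Lambda$ satisfies
\[
 G_\Lambda(k)=\{M\mid \Pi\Lambda\subset M\subset\Lambda,\ j(M)=0\}.
\]
We denote by $K_\Lambda^+\subset J^0$ the compact open subgroup of elements which stabilise $\Lambda$ and act trivially on $\Lambda/\Pi\Lambda$. It acts trivially on $G_\Lambda$.

A quasi-compact subset of $\Mscr$ meets only finitely many $G_\Lambda$. Indeed, its points lie between two fixed lattices, and only finitely many minimal lattices lie between two fixed lattices.

\subsection{The complex $\Bscr$}

\begin{definition}
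Let $\Bscr$ be the following simplicial complex. Its vertices are the minimal lattices $\Lambda$ with $j(\Lambda)\in\{m-1,m,m+1\}$. Its simplices are the chains $\delta=(\Lambda_1\subsetneq\dots\subsetneq\Lambda_t)$ of vertices with $\Pi\Lambda_t\subset\Lambda_1$. For such a simplex let $G_\delta$ be the reduced intersection of the $G_{\Lambda_i}$. It is the Grassmannian of all $M$ with $\Pi\Lambda_t\subset M\subset\Lambda_1$ and $j(M)=0$.
\end{definition}

\begin{lemma}\label{lem complex}
\begin{enumerate}
\item $\Bscr$ is connected and simply connected.
\item For $M\in\Mscr(k)$, the vertices $\Lambda$ with $M\in G_\Lambda$ span an empty or connected subcomplex of $\Bscr$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) As $e\geq3$, the complex $\Bscr$ is the subcomplex of the Bruhat-Tits building spanned by the vertices of three types. The building is contractible. We remove the vertices of the other types, one type at a time. Vertices of the same type are not adjacent. At each step the link of a removed vertex is a type-selected subcomplex of a spherical building, with at least three types. Such a complex is shellable \cite{Bj84} of dimension at least two, hence connected and simply connected. By van Kampen's theorem no step changes $\pi_0$ or $\pi_1$.

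(2) The minimal lattices with $M\subset\Lambda\subset\Pi^{-1}M$ form a finite set which is closed under sums and intersections. If it is non-empty, let $\Lambda_-$ and $\Lambda_+$ be its smallest and largest elements. Then $\Pi\Lambda_+\subset\Lambda_-$. So the set corresponds to the set of all subspaces of the $\FF_{p^h}$-vector space $\Lambda_+^\Phi/\Lambda_-^\Phi$. The vertices in question are the subspaces whose dimension lies in a given set of three consecutive integers. If only one of these dimensions occurs, it is that of the zero space or of the whole space, and there is a single vertex. Otherwise at least two consecutive dimensions occur, and the incidence graph is connected.
\end{proof}

\section{Subvarieties of small codimension in Grassmannians}\label{sect grass}

We write $\Gr(a,b)$ for the Grassmannian of subspaces of codimension $a$ in $k^{a+b}$. Its Chow ring has a basis of Schubert classes $\varsigma_\lambda$, indexed by the partitions with at most $a$ parts, each of size at most $b$. The class of a subvariety is a non-zero combination of the $\varsigma_\lambda$ with non-negative coefficients. A sub-Grassmannian is the set of subspaces lying between two fixed ones.

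\begin{lemma}\label{lem schubert}
\begin{enumerate}
\item Two subvarieties of $\Gr(a,b)$ meet if their codimensions add up to less than $a+b$.
\item A subvariety of codimension at most $\min(a',b')$ meets every sub-Grassmannian $\Gr(a',b')$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The product $\varsigma_\lambda\varsigma_\mu$ is effective. It vanishes only if $\lambda_i+\mu_{a+1-i}>b$ for some $i$. In that case both summands are positive, so
\[
 |\lambda|+|\mu|\geq(\lambda_i+i-1)+(\mu_{a+1-i}+a-i)\geq a+b .
\]
Hence the product of the classes of the two subvarieties is non-zero.

(2) A partition of size at most $\min(a',b')$ fits in the smaller rectangle, and restriction maps $\varsigma_\lambda$ to $\varsigma_\lambda$. So the class of the subvariety has non-zero restriction.
\end{proof}

We need two connectedness theorems. Both hold in any characteristic.

\begin{theorem}[Hansen \cite{Hn83}]\label{thm hansen}
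Let $G=\Gr(a,b)$ with $a,b\geq1$, and let $\varphi:Y\to G\times G$ be a morphism from a complete irreducible variety. If $\varphi(Y)$ has codimension less than $a+b-1$, then the preimage of the diagonal is connected.
\end{theorem}

\begin{theorem}[{Grothendieck \cite[Exp.~XIII, Thm.~2.1]{SGA2}}]\label{thm groth}
Let $R$ be a complete noetherian local domain of dimension $d$ and let $a_1,\dots,a_c$ lie in its maximal ideal. Then $\Spec R/(a_1,\dots,a_c)$ cannot be disconnected by removing a closed subset of dimension less than $d-c-1$.
\end{theorem}

\begin{proposition}\label{prop embedding}
Let $G=\Gr(a,b)$ with $a+b\geq2c+2$, and let $\varphi:Y\to G$ be a morphism from a connected proper $k$-scheme. Assume that for every $y\in Y(k)$ the following holds.
\begin{itemize}
\item[$(*)$] The map $\widehat\Oscr_{G,\varphi(y)}\to\widehat\Oscr_{Y,y}$ is surjective, and its kernel has the same radical as an ideal with $c$ generators.
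\end{itemize}
Then $\varphi$ is a closed immersion.
\end{proposition}

\begin{proof}
The morphism $\varphi$ is proper and unramified, hence finite. We may assume $d:=\dim G>0$. Every irreducible component $Y_i$ of $Y$ has dimension at least $d-c$.

We call $Y_i$ and $Y_{i'}$ adjacent if $\dim(Y_i\cap Y_{i'})\geq d-c-1$. The resulting graph is connected. To see this, divide the components into two non-empty sets, with unions $Y'$ and $Y''$. They meet at some point $y$, and Theorem~\ref{thm groth} applied to $\widehat\Oscr_{Y,y}$ gives $\dim_y(Y'\cap Y'')\geq d-c-1$.

Each $Y_i\times_GY_l$ is non-empty by Lemma~\ref{lem schubert}~(1), and connected by Theorem~\ref{thm hansen} since $2c<a+b-1$. If $Y_i$ and $Y_{i'}$ are adjacent, then $(Y_i\cap Y_{i'})\times_GY_l$ is non-empty since $2c+1<a+b$. The same holds in the second variable. Therefore $Y\times_GY$ is connected.

As $\varphi$ is unramified and separated, the diagonal of $Y\times_GY$ is open and closed. So it is everything. Thus $\varphi$ is a finite monomorphism, i.e.\ a closed immersion.
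\end{proof}

\section{Monodromy on the basic Newton stratum}\label{sect monodromy}

\subsection{The torsor of quasi-isogenies}

Let $T$ be the sheaf of quasi-isogenies $\XX\to\Gscr$ of height zero on the pro-\'etale site of $X^b$.

\begin{lemma}
$T$ is a torsor under the locally profinite group $J^0$.
\end{lemma}

\begin{proof}
Over a perfect base, the quasi-isogenies from $\XX$ to a group with fibres isogenous to $\XX$ form a pro-\'etale $J$-torsor. See \cite[Prop.~4.3.13]{CS17} and its proof, or \cite[Thm.~I.2.1]{FS}. The height is locally constant and takes every integer value on $J$. Perfection does not change the pro-\'etale site. So it suffices to show the following: if $U$ is a reduced affine $X^b$-scheme and $\psi:\XX\to\Gscr$ is a homomorphism over the perfection of $U$, then a multiple of $\psi$ is defined over $U$.

Let $\Psi_i:\Gscr\to\Gscr^{(p^{hi})}$ be $p^{-r_0i}$ times the relative Frobenius, and similarly for $\XX$. There is a constant $C$ such that $p^C\Psi_i^{\pm1}$ are isogenies for all $i$. On geometric fibres this holds because every Dieudonn\'e lattice is at bounded distance from a $\Phi$-stable lattice \cite[Prop.~2.17]{RZ96}. It then holds over $U$, because it is a closed condition \cite[Prop.~2.9]{RZ96}. Now
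\[
 p^{2C}\psi=(p^C\Psi_i^{-1})\circ\psi^{(p^{hi})}\circ(p^C\Psi_i).
\]
For fixed $t$ and large $i$, the restriction of $\psi^{(p^{hi})}$ to the $p^t$-torsion is defined over $U$. Hence so is the restriction of $p^{2C}\psi$, for every $t$.
\end{proof}

For a compact open subgroup $K\subset J^0$, the quotient $T/K$ is locally constant. It is therefore a separated \'etale $X^b$-scheme \cite[Lemma~7.3.9]{BS15}. Thus $T=\varprojlim T/K$ is a scheme, and the universal quasi-isogeny defines a $J^0$-equivariant morphism
\[
 f:T\longrightarrow\Mscr .
\]
For a vertex $\Lambda$ and a simplex $\delta$ of $\Bscr$ we put $T_\Lambda=f^{-1}(G_\Lambda)$ and $T_\delta=f^{-1}(G_\delta)$. We call the connected components of $T_\Lambda$ the \emph{pieces over $\Lambda$}.

\subsection{The geometry of pieces}

\begin{lemma}\label{lem local}
Let $K\subset K_\Lambda^+$ be an open subgroup and let $Y=T_\Lambda/K$. Then $Y$ is finite over $X^b$, and the morphism $Y\to G_\Lambda$ induced by $f$ satisfies $(*)$.
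\end{lemma}

\begin{proof}
The scheme $Y$ is closed in $T/K$. Let $U\to X^b$ be affine and pro-\'etale, with a section of $T$. Then $(T/K)_U$ is a disjoint union of copies of $U$, indexed by the cosets of $K$. The image of $U$ in $\Mscr$ meets only finitely many translates of $G_\Lambda$, and the stabiliser of $\Lambda$ is compact. So $Y_U$ meets only finitely many of the copies. By descent, $Y$ is finite over $X^b$.

Let $t\in T_\Lambda(k)$ have images $y\in Y$ and $x\in X$. The quasi-isogeny given by $t$ extends uniquely to the infinitesimal neighbourhoods of $x$ in $X$. This gives a morphism
\[
 \widehat X_x\longrightarrow\widehat\Mscr_{f(t)}=\Def(\Gscr_x).
\]
Since $\Gscr$ is immersive, it is a closed immersion defined by $c$ equations. Hence
\[
 \widehat X_x\times_\Mscr G_\Lambda=\Spf R,\qquad R=\widehat\Oscr_{G_\Lambda,f(t)}/(a_1,\dots,a_c).
\]
As $T/K$ is \'etale over $X^b$, rigidity of quasi-isogenies identifies $\widehat Y_y$ with the intersection of $\Spf R$ and $\widehat{X^b}_x$.

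The pullbacks to $\Spec R$ of $\Gscr$ and of the universal group on $G_\Lambda$ agree over $\Spf R$. So they are isomorphic \cite[Lemma~II.4.16]{Me72}. The second one is isoclinic. Thus $\Spec R_{\rm red}\to X$ factors through $X^b$, and $\widehat\Oscr_{Y,y}$ is the quotient of $R$ by a nilpotent ideal.
\end{proof}

\begin{proposition}\label{prop pieces}
Let $\Lambda$ be a vertex of $\Bscr$.
\begin{enumerate}
\item Every piece $W$ over $\Lambda$ maps isomorphically to a connected component of $T_\Lambda/K$, for each open subgroup $K\subset K^+_\Lambda$. The morphism $f:W\to G_\Lambda$ is a closed immersion.
\item $K^+_\Lambda$ acts freely on the set of pieces over $\Lambda$, with finitely many orbits.
\item For every piece $W$ over $\Lambda$ and every simplex $\delta$ containing $\Lambda$, the intersection $W\cap T_\delta$ is non-empty and connected.
\end{enumerate}
\end{proposition}

\begin{proof}
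(1) By Lemma~\ref{lem local} and Proposition~\ref{prop embedding}, every connected component of every $T_\Lambda/K$ embeds in $G_\Lambda$. The transition maps between such components are finite \'etale and injective, so they are isomorphisms. We conclude by passing to the limit.

(2) The orbits correspond to the connected components of the noetherian scheme $T_\Lambda/K_\Lambda^+$. Suppose that $g\in K_\Lambda^+$ stabilises $W$. It acts trivially on $G_\Lambda$, so by (1) it fixes the points of $W$. As $J^0$ acts freely on $T$, we get $g=1$.

(3) We have $G_\delta=\Gr(a',b')$ with $a'\geq m-1\geq c$ and $b'\geq e-m-1\geq c$. The irreducible components of $f(W)$ have codimension at most $c$ in $G_\Lambda$. So they meet $G_\delta$ by Lemma~\ref{lem schubert}~(2). By $(*)$ and Krull's theorem, the irreducible components of $f(W)\cap G_\delta$ have codimension at most $c$ in $G_\delta$. Since $2c<e-2\leq a'+b'$, any two of them meet by Lemma~\ref{lem schubert}~(1). Thus $f(W)\cap G_\delta$ is connected, and by (1) it is homeomorphic to $W\cap T_\delta$.
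\end{proof}

\subsection{Gluing the pieces}\label{ss sheets}

Let $T'\subset T$ be the reduced union of the $T_\Lambda$ over all vertices $\Lambda$ of $\Bscr$. It is closed and $J^0$-stable. We define $Z\subset X^b$ to be its image, with the reduced structure. The group $J^0$ has three orbits on the vertices, so $Z$ is closed by Lemma~\ref{lem local}, and $T'$ is the restriction of $T$ to $Z$.

\begin{proof}[Proof of Theorem~\ref{thm lattice}]
By Proposition~\ref{prop pieces}~(3), the map $\pi_0(T_\delta)\to\pi_0(T_\Lambda)$ is bijective whenever $\Lambda\in\delta$. So the sets $\pi_0(T_\delta)$ form a local system on $\Bscr$. It is constant by Lemma~\ref{lem complex}~(1). Let $\Pscr$ be its set of global sections. An element of $\Pscr$ is a family $(W_\Lambda)$ with one piece over each vertex, and every piece belongs to exactly one such family. We call $\bigcup_\Lambda W_\Lambda$ the \emph{sheet} of the family.

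Distinct families have disjoint sheets. Indeed, let $t\in T'(k)$. For each vertex $\Lambda$ with $f(t)\in G_\Lambda$ there is one piece over $\Lambda$ through $t$. If two such vertices form an edge $\delta$, then the two pieces contain the same component of $T_\delta$, so they belong to the same family. By Lemma~\ref{lem complex}~(2), all pieces through $t$ belong to one family.

We choose a sheet $\widetilde Z$ which has a point above $Z_0$. Let $\Gamma\subset J^0$ be its stabiliser, so that $J^0/\Gamma$ is a subset of $\Pscr$. Fix a vertex $\Lambda$. By Proposition~\ref{prop pieces}~(2), the group $K_\Lambda^+$ acts freely on $\Pscr$ with finitely many orbits. Therefore $\Gamma\cap K^+_\Lambda=1$ and $K^+_\Lambda\backslash J^0/\Gamma$ is finite. So $\Gamma$ is discrete and cocompact.

It remains to make $\widetilde Z$ an \'etale torsor. For an open subgroup $K\subset K_\Lambda^+$ let $\widetilde Z_K$ be the image of $\widetilde Z$ in $T'/K$. The images of the pieces in $T'/K$ are closed by Proposition~\ref{prop pieces}~(1). They form a locally finite family: a quasi-compact open subset meets the images of only finitely many $T_{\Lambda'}$, and each $T_{\Lambda'}$ contributes finitely many members. Sheets in different $K$-orbits have disjoint images. Hence $\widetilde Z_K$ is open and closed in $T'/K$, and in particular \'etale over $Z$.

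Since $K$ acts freely on $\Pscr$, the map $\widetilde Z(k)\to\widetilde Z_K(k)$ is bijective. So the finite \'etale transition maps between the $\widetilde Z_K$ are isomorphisms, and $\widetilde Z=\varprojlim\widetilde Z_K$ is a subscheme of $T'$ which is \'etale over $Z$. The group $\Gamma$ acts simply transitively on its non-empty fibres.

The image of $\widetilde Z$ in $Z$ is open. It is also closed, because $\Gamma$ has finitely many orbits on the vertices of $\Bscr$ and each piece is proper. It is connected, because $\Bscr$ is connected and the pieces over adjacent vertices meet. So the image is $Z_0$. The required quasi-isogeny is the restriction of the universal one.
\end{proof}

\section{Small Ekedahl-Oort strata}\label{sect EO}

From now on we also assume that $\omega$ is ample.

\subsection{Equations for the small strata}

The Dieudonn\'e crystal of $\Gscr[p]$ defines a morphism from $X$ to the stack of $\GL_n$-zips of type $(r,s)$. We recall the description of its points from \cite[Thm.~1.1]{Vi14} and \cite{VW13}; see also \cite{Ha15}.

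Let $(L_i)_{i\in\ZZ}$ be the standard decreasing lattice chain in $W(k)[1/p]^n$, with $L_0=W(k)^n$ and $L_{i+n}=pL_i$. Let $\tau$ be the element of length zero of the extended affine Weyl group with $\tau L_i=L_{i+s}$. We number the simple reflections of $S_n$ so that the $i$-th one moves only the $L_{i'}$ with $i'\equiv i \bmod n$.

The points of the stack are indexed by the minimal length coset representatives $w\in S_n$ for a maximal parabolic subgroup. The index of the simple reflection which this subgroup omits is $r$ or $s$, according to conventions; we only use that it is divisible by $e$. The point $w$ has codimension $rs-\ell(w)$. If $\Gscr_x[p]$ has type $w$, then the Dieudonn\'e module of $\Gscr_x$ is isomorphic to $L_0$ with
\begin{equation}\label{eq normal form}
 F=g_1\,w\tau\,g_2\,\sigma,\qquad g_1,g_2\in\GL_n(W(k)),\quad g_1\equiv g_2\equiv1 \bmod p .
\end{equation}

Let $X_w\subset X$ be the locus of type $w$, and let $X_{\leq i}$ be the union of the $X_w$ with $\ell(w)\leq i$. It is closed, and we give it the reduced structure. We put
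\[
 S:=X_{\leq c+2}.
\]

\begin{lemma}\label{lem equations}
The set $S$ is the common zero locus of $\dim X-2$ sections of a very ample power of $\omega$.
\end{lemma}

\begin{proof}
By \cite[Thm.~I.1.1]{GK19}, the closure of the point $w$ in the stack carries a section $h_w$ of a positive power of $\omega$ whose non-vanishing locus is $w$. The theorem applies for all $p$, since the character defining $\omega$ is ample and minuscule.

Let $\ell(w)=i$. The pullback of $h_w$ is defined on a closed subscheme of $X_{\leq i}$ containing the open subset $X_w$, and it vanishes outside $X_w$. A power of it therefore glues with the zero section on $X_{\leq i}\setminus X_w$. Taking suitable powers and summing over all $w$ of length $i$, we get a section on $X_{\leq i}$ with zero locus $X_{\leq i-1}$. A power of this section extends to $X$, because $\omega$ is ample. We use these sections for $i=c+3,\dots,rs$. Their number is $rs-c-2=\dim X-2$.
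\end{proof}

The complement of $S$ is thus covered by $\dim X-2$ affine open subsets. This allows us to apply the following Lefschetz theorems. Let $\widehat X$ be the formal completion of $X$ along $S$.

\begin{theorem}\label{thm lefschetz}
Let $S$ be a closed subset of a smooth connected projective variety $X$, defined set-theoretically by at most $\dim X-2$ forms.
\begin{enumerate}
\item {\rm(Cutkosky \cite{Cu97})} $S$ is connected and $\pi_1(S)\to\pi_1(X)$ is an isomorphism.
\item {\rm(Hartshorne \cite[Ch.~IV, Prop.~1.1]{Hs70})} $S$ meets every divisor of $X$. For every open $U\supset S$ and every vector bundle $\mathscr V$ on $U$, the map $H^0(U,\mathscr V)\to H^0(\widehat X,\widehat{\mathscr V})$ is bijective.
\end{enumerate}
\end{theorem}

\subsection{The position of the small strata}

\begin{lemma}\label{lem S in Z}
We have $S\subset Z$.
\end{lemma}

\begin{proof}
Let $x\in S(k)$ have type $w$. Since $w$ is a minimal coset representative, the indices of the simple reflections occurring in $w$ form an interval which is empty or contains the omitted index. The interval has at most $c+2$ elements. Modulo $e$, these indices therefore lie in an interval $[-a,b]$ with $a,b\geq0$ and $a+b\leq c+1\leq m$.

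We claim that for some $j\in\{m-1,m,m+1\}$ no element of $[-a,b]$ is congruent to $-j$ modulo $e$. Suppose not. Since $a,b\leq m$, the interval then contains $-(m-1)$ and $e-m-1$, and also one of $-m$ and $e-m$. This gives $a+b\geq e-1\geq2c+2$, a contradiction.

For this $j$, equation (\ref{eq normal form}) shows that $FL_i=L_{i+s}$ for all $i\equiv-j\bmod e$. For these $i$ we get $\Phi L_i=L_i$ and $\Pi L_i=L_{i+e}$. So $\Gscr_x$ is isoclinic, and $\Lambda=L_{-j}$ is a minimal lattice with $\Pi\Lambda\subset L_0\subset\Lambda$. Any quasi-isogeny $\XX\to\Gscr_x$ of height zero makes $\Lambda$ a vertex of $\Bscr$ with $L_0\in G_\Lambda$. Hence $x\in Z$.
\end{proof}

\section{Construction of the abelian scheme}\label{sect abelian}

In this section we prove Theorem~\ref{thm main}. The connected set $S$ lies in one component of $Z$. So Theorem~\ref{thm lattice} gives a cocompact lattice $\Gamma\subset J^0$, an \'etale $\Gamma$-torsor $\widetilde S\to S$ and an equivariant quasi-isogeny
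\[
 \rho:\XX_{\widetilde S}\longrightarrow\Gscr_{\widetilde S}.
\]
We may replace $\Gamma$ by any subgroup $\Gamma'$ of finite index. Indeed, by Theorem~\ref{thm lefschetz}~(1) the finite \'etale cover $\widetilde S/\Gamma'\to S$ extends to $X$. We then replace $X$ by a connected component of the extension, and $S$ by its preimage, to which Theorem~\ref{thm lefschetz} still applies. These replacements produce the cover $X'$ of Theorem~\ref{thm main}.

\subsection{The global data}

As $e\geq3$, the group $J^0$ has Kazhdan's property (T). So $\Gamma$ has finite abelianisation, and we may assume that $\Gamma$ is a cocompact lattice in $\SL_e(D)$. This group has rank $e-1\geq2$. Margulis' arithmeticity theorem \cite[Ch.~IX, Thm.~1.11]{Ma91} gives the following data:
\begin{itemize}
\item a number field $\Fsf$ and a place $v$ with $\Fsf_v=\QQ_p$;
\item a simply connected, absolutely almost simple group $\Isf$ over $\Fsf$ which is compact at all archimedean places;
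\item an isomorphism of $\QQ_p$-groups $\Isf_{\Fsf_v}\cong\SL_{e,D}$ under which $\Gamma$ is commensurable with $\Isf(O_\Fsf[1/v])$.
\end{itemize}
We may assume $\Gamma\subset\Isf(O_\Fsf[1/v])$. The group $\Isf$ has type $A_{n-1}$ and is compact at infinity. Hence $\Fsf$ is totally real and $\Isf=\SU(\Bsf,\dagger)$. Here $\Bsf$ is a central simple algebra over a CM extension $\Ksf$ of $\Fsf$, and $\dagger$ is a positive involution of the second kind. The place $v$ splits in $\Ksf$. For one of the two places $v'$ above it, the isomorphism above is induced by an isomorphism of algebras $\Bsf_{v'}\cong M_e(D)=\End(\XX)_\QQ$.

Let $\Esf$ be the compositum of $\Ksf$ with an imaginary quadratic field in which $p$ splits. No $p$-adic place of $\Esf$ is fixed by complex conjugation. So these places form a disjoint union
\[
 \Sigma_1\sqcup\overline\Sigma_1\sqcup\Sigma_0\sqcup\overline\Sigma_0,
\]
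where $\Sigma_1$ is the set of places above $v'$. For $u\in\Sigma_1$ we have $\Esf_u=\QQ_p$.

\begin{lemma}\label{lem base point}
After shrinking $\Gamma$, there is an abelian variety $A_0$ over $k$ with the following structures: an $O_\Esf$-action, a polarisation $\lambda_0$ of degree prime to $p$ which induces complex conjugation on $\Esf$, a full level structure $\eta_0$ of some level $\geq3$ prime to $p$, and an action of $\Gamma$ by $\Esf$-linear quasi-isogenies. They have the following properties.
\begin{enumerate}
\item There is an $N\geq1$ such that $A_0[u^\infty]\cong\XX^N$, equivariantly for $\Gamma$, for all $u\in\Sigma_1$.
\item For $u\in\Sigma_0$, the group $A_0[u^\infty]$ is \'etale and $\Gamma$ acts on it by automorphisms.
\item $\Gamma$ preserves $\lambda_0$, the prime-to-$p$ Tate module and $\eta_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Honda-Tate theory over $\overline\FF_p$ \cite[\S V.2]{HT01}, one may prescribe a slope in $[0,1]\cap\QQ$ at each $p$-adic place of a CM field, provided that the slopes at conjugate places add up to $1$. So there is an abelian variety $A_1$ with $\Esf$-action up to isogeny such that $A_1[u^\infty]$ is isoclinic of the same slope as $\XX$ for $u\in\Sigma_1$, and \'etale for $u\in\Sigma_0$.

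In the isogeny category put $A_0=\Bsf\otimes_\Ksf A_1$. The algebra $\Bsf\otimes_\Ksf\Esf$ acts on it and carries the positive involution given by $\dagger$ and complex conjugation. By \cite[Lemma~9.2]{Ko92} there is a polarisation $\lambda_0$ inducing this involution. It is preserved by $\Isf(\Fsf)$.

Let $u\in\Sigma_1$. Up to isogeny, isoclinic groups of the slope of $\XX$ with an action of $\Bsf_{v'}=M_e(D)$ are the same as modules over the simple algebra $M_e(D)\otimes D^{\rm op}$. The group $\XX$ corresponds to the simple module. So $A_0[u^\infty]$ is equivariantly isogenous to a power $\XX^N$. The height of $A_0[u^\infty]$ is $2\dim A_0/[\Esf:\QQ]$, so $N$ does not depend on $u$.

We choose $A_0$ in its isogeny class so that $O_\Esf$ acts, (1) holds, and $\lambda_0$ identifies $A_0[\bar u^\infty]$ with the dual of $A_0[u^\infty]$ for all $u\mid p$. After multiplication by an integer prime to $p$, the quasi-isogeny $\lambda_0$ is a polarisation. We choose any $\eta_0$. The remaining conditions are congruence conditions away from $v$, so they hold on a subgroup of finite index of $\Gamma$.
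\end{proof}

Let $\Ascr$ be the moduli scheme over $k$ of abelian varieties with $O_\Esf$-action, polarisation and level structure of the same type as $A_0$, such that $A[u^\infty]$ is \'etale for $u\in\Sigma_0$. The last condition is open and closed. The scheme $\Ascr$ is finite over a Siegel moduli scheme. So it is quasi-projective, and its Hodge line bundle $\omega_\Ascr$ is ample \cite[Ch.~V]{FC90}.

\begin{lemma}\label{lem hodge}
Let $U$ be an $X$-scheme and let $A\in\Ascr(U)$ be given together with isomorphisms $A[u^\infty]\cong\Gscr_U^N$ for $u\in\Sigma_1$. Then there is an isomorphism, compatible with base change, between the pullbacks to $U$ of $\omega_\Ascr^{p-1}$ and of $\omega^{2N(p-1)\#\Sigma_1}$.
\end{lemma}

\begin{proof}
We decompose $A[p^\infty]$ according to the places of $\Esf$. The factors at $\Sigma_0$ do not contribute to the Hodge bundle. Those at $\overline\Sigma_0$ are multiplicative, so the Verschiebung trivialises the $(p-1)$-st power of their Hodge line bundle. The factors at $\overline\Sigma_1$ are copies of $(\Gscr^\vee)^N$. Let $\omega'$ be the Hodge line bundle of $\Gscr^\vee$. The Hodge filtration and the conjugate filtration compute the determinant of the Dieudonn\'e crystal on $X$ in two ways, which gives $\omega\otimes\omega'^{-1}\cong(\omega\otimes\omega'^{-1})^p$. Hence $\omega'^{\,p-1}\cong\omega^{p-1}$.
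\end{proof}

\subsection{The formal abelian scheme}

Let $S_i$ be the $i$-th infinitesimal neighbourhood of $S$ in $X$. The torsor $\widetilde S$ lifts uniquely to an \'etale $\Gamma$-torsor $\widetilde S_i\to S_i$. By rigidity, $\rho$ lifts uniquely to $\widetilde S_i$, and the lift is equivariant. Using $\rho$ at $\Sigma_1$ and its inverse dual at $\overline\Sigma_1$, we obtain a quasi-isogeny over $\widetilde S_i$
\[
 A_0[p^\infty]\longrightarrow\prod_{u\in\Sigma_1}\bigl(\Gscr\times\Gscr^\vee\bigr)^N\times\prod_{u\in\Sigma_0\sqcup\overline\Sigma_0}A_0[u^\infty].
\]
As in \cite[ch.~6]{RZ96}, it is induced by a unique $p$-power quasi-isogeny $A_0\to A$ to an abelian scheme over $\widetilde S_i$. Locally, one multiplies by a power of $p$ and divides $A_0$ by the kernel. The $O_\Esf$-action, $\lambda_0$ and $\eta_0$ carry over to $A$, so we get a morphism $\widetilde S_i\to\Ascr$.

An element $\gamma\in\Gamma$ induces a quasi-isogeny between $\gamma^*A$ and $A$. By Lemma~\ref{lem base point} and the equivariance of $\rho$, it is an isomorphism on the Barsotti-Tate group and on the prime-to-$p$ Tate module. It respects all structures and is the identity on the factors $\Gscr^N$. So everything descends to $S_i$, compatibly in $i$. We obtain a morphism
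\[
 \widehat\varphi:\widehat X\longrightarrow\Ascr
\]
and isomorphisms $(\widehat\varphi^*A^{\rm univ})[u^\infty]\cong\Gscr^N_{\widehat X}$ for $u\in\Sigma_1$.

\subsection{Algebraisation}\label{ss algebraisation}

\begin{proof}[Proof of Theorem~\ref{thm main}]
We embed $\Ascr$ in a projective space by a power of $\omega_\Ascr^{p-1}$ and denote its closure by $\overline\Ascr$. By Lemma~\ref{lem hodge}, the homogeneous coordinates pull back under $\widehat\varphi$ to sections of a power of $\omega$ on $\widehat X$. By Theorem~\ref{thm lefschetz}~(2) these come from sections on $X$, which satisfy the equations of $\overline\Ascr$. They have no common zero on $S$. Hence $\widehat\varphi$ is the completion of a morphism $\varphi:U\to\Ascr$ on an open neighbourhood $U$ of $S$. Let $A$ be the corresponding abelian scheme.

For $u\in\Sigma_1$ and $t\geq1$, the formal isomorphism $A[u^t]\cong\Gscr^N[p^t]$ and its inverse are maps of vector bundles, namely of the affine algebras. By Theorem~\ref{thm lefschetz}~(2) they extend uniquely to $U$. By uniqueness the extensions are mutually inverse homomorphisms of Hopf algebras, compatible in $t$. So $A[u^\infty]\cong\Gscr_U^N$.

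It remains to extend $\varphi$ to $X$. The complement of $U$ has codimension at least two, because $S$ meets every divisor. For a prime $\ell\neq p$, the Tate module $T_\ell A$ therefore extends to a local system on $X$, by purity of the branch locus. Let $X^\sharp$ be the normalisation of the closure of the graph of $\varphi$ in $X\times\overline\Ascr$. Every local ring of $X^\sharp$ other than the function field is dominated by a discrete valuation ring of $k(X)$. Over such a ring $T_\ell A$ is unramified. So $A$ has good reduction, and its additional structures extend. Thus $X^\sharp$ maps to $\Ascr$.

The scheme $X^\sharp$ is normal. By de Jong's theorem \cite{dJ98}, homomorphisms of Barsotti-Tate groups over it are the same as homomorphisms of their generic fibres. So the isomorphisms $A[u^\infty]\cong\Gscr^N$ extend to $X^\sharp$. By Lemma~\ref{lem hodge}, the ample bundle $\omega_\Ascr^{p-1}$ is then trivial on the fibres of $X^\sharp\to X$. These fibres are proper and finite over $\overline\Ascr$, so they have dimension zero. Hence $X^\sharp\to X$ is finite and birational, and thus an isomorphism. This extends $A$ and the isomorphism $A[u^\infty]\cong\Gscr^N$ to all of $X$.
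\end{proof}

\section{An example in codimension $2e-2$}\label{sect example}

Let $k=\overline\FF_p$ and $e\geq2$. We take two connected examples with $c=0$ from the introduction: a variety $X_1$ with a group $\Gscr_1$ for the signature $(e-1,e-1)$, and a curve $C$ with a group $\Gscr_2$ for the signature $(1,1)$. The curve has genus at least two. By a theorem of Raynaud \cite[\S4.3]{Ra82}, we may assume that it has positive $p$-rank after passing to a finite \'etale cover. Then there is a character $\chi:\pi_1(C)\to\ZZ_p^\times$ of infinite order. On $X=X_1\times C$ we put
\[
 \Gscr=\Gscr_1\times(\Gscr_2\otimes\chi).
\]
Twisting does not change the group over formal neighbourhoods of points, and it changes the Hodge line bundle by a torsion bundle. So $\Gscr$ is immersive and $\omega$ is ample. We have $r=s=e$ and $c=2e-2$.

Suppose that the conclusion of Theorem~\ref{thm main} held. On a finite \'etale cover of $C$, both $\Gscr_2$ and $\Gscr_2\otimes\chi$ would then be direct factors of the Barsotti-Tate group of an abelian scheme. This abelian scheme is defined over a finite field. Taking determinants, the unit-root isocrystal of $\chi^2$ would lie in the tensor category generated by its isocrystal. By Crew's theorem \cite{Cr92}, the radical of the geometric monodromy group of that isocrystal is unipotent. So every object of rank one in this category has finite order, contrary to the choice of $\chi$.

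\begin{thebibliography}{SGA2}

\bibitem[Bj84]{Bj84} A.~Bj\"orner, \emph{Some combinatorial and algebraic properties of Coxeter complexes and Tits buildings}, Adv. Math. \textbf{52} (1984).

\bibitem[Bo15]{Bo15} G.~Boxer, \emph{Torsion in the coherent cohomology of Shimura varieties and Galois representations}, thesis, Harvard University, 2015.

\bibitem[BS15]{BS15} B.~Bhatt and P.~Scholze, \emph{The pro-\'etale topology for schemes}, Ast\'erisque \textbf{369} (2015).

\bibitem[Cr92]{Cr92} R.~Crew, \emph{$F$-isocrystals and their monodromy groups}, Ann. Sci. \'Ecole Norm. Sup. \textbf{25} (1992).

\bibitem[CS17]{CS17} A.~Caraiani and P.~Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. \textbf{186} (2017).

\bibitem[Cu97]{Cu97} S.~D.~Cutkosky, \emph{Simple connectedness of projective varieties}, Proc. Amer. Math. Soc. \textbf{125} (1997), 679--684.

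\bibitem[dJ98]{dJ98} A.~J.~de~Jong, \emph{Homomorphisms of Barsotti-Tate groups and crystals in positive characteristic}, Invent. Math. \textbf{134} (1998).

\bibitem[Dr12]{Dr12} V.~Drinfeld, \emph{On a conjecture of Deligne}, Mosc. Math. J. \textbf{12} (2012).

\bibitem[FC90]{FC90} G.~Faltings and C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[FH79]{FH79} W.~Fulton and J.~Hansen, \emph{A connectedness theorem for projective varieties, with applications to intersections and singularities of mappings}, Ann. of Math. \textbf{110} (1979).

\bibitem[FS]{FS} L.~Fargues and P.~Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[GK19]{GK19} W.~Goldring and J.-S.~Koskivirta, \emph{Strata Hasse invariants, Hecke algebras and Galois representations}, Invent. Math. \textbf{217} (2019).

\bibitem[Ha15]{Ha15} P.~Hamacher, \emph{The geometry of Newton strata in the reduction modulo $p$ of Shimura varieties of PEL type}, Duke Math. J. \textbf{164} (2015).

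\bibitem[Hn83]{Hn83} J.~Hansen, \emph{A connectedness theorem for flagmanifolds and Grassmannians}, Amer. J. Math. \textbf{105} (1983).

\bibitem[Hs70]{Hs70} R.~Hartshorne, \emph{Ample subvarieties of algebraic varieties}, Lecture Notes in Math. 156, Springer, 1970.

\bibitem[HT01]{HT01} M.~Harris and R.~Taylor, \emph{The geometry and cohomology of some simple Shimura varieties}, Ann. of Math. Studies 151, Princeton, 2001.

\bibitem[Ko92]{Ko92} R.~Kottwitz, \emph{Points on some Shimura varieties over finite fields}, J. Amer. Math. Soc. \textbf{5} (1992).

\bibitem[KP21]{KP21} R.~Krishnamoorthy and A.~P\'al, \emph{Rank 2 local systems and abelian varieties}, Selecta Math. \textbf{27} (2021).

\bibitem[Kr22]{Kr22} R.~Krishnamoorthy, \emph{Rank 2 local systems, Barsotti-Tate groups, and Shimura curves}, Algebra Number Theory \textbf{16} (2022).

\bibitem[Ma91]{Ma91} G.~A.~Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

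\bibitem[Me72]{Me72} W.~Messing, \emph{The crystals associated to Barsotti-Tate groups}, Lecture Notes in Math. 264, Springer, 1972.

\bibitem[Ra82]{Ra82} M.~Raynaud, \emph{Sections des fibr\'es vectoriels sur une courbe}, Bull. Soc. Math. France \textbf{110} (1982).

\bibitem[RZ96]{RZ96} M.~Rapoport and Th.~Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Studies 141, Princeton, 1996.

\bibitem[SGA2]{SGA2} A.~Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968.

\bibitem[Vi14]{Vi14} E.~Viehmann, \emph{Truncations of level 1 of elements in the loop group of a reductive group}, Ann. of Math. \textbf{179} (2014).

\bibitem[VW13]{VW13} E.~Viehmann and T.~Wedhorn, \emph{Ekedahl-Oort and Newton strata for Shimura varieties of PEL type}, Math. Ann. \textbf{356} (2013).

\bibitem[Xi13]{Xi13} J.~Xia, \emph{On the deformation of a Barsotti-Tate group: the case of a curve}, preprint, 2013.

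\end{thebibliography}
\end{document}
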